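\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{claim}[thm]{Claim}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\newcommand{\Z}{\mathbf Z}
\newcommand{\Q}{\mathbf Q}
\newcommand{\R}{\mathbf R}
\newcommand{\PP}{\mathbf P}
\newcommand{\Gm}{\mathbf G_m}
\newcommand{\cG}{\mathcal G}
\newcommand{\cB}{\mathcal B}
\newcommand{\cH}{\mathcal H}
\newcommand{\an}{\mathrm{an}}
\DeclareMathOperator{\gdeg}{gdeg}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\sh}{sh}
\DeclareMathOperator{\val}{val}

\begin{document}

\title[Gauss degrees on very general abelian varieties]
{Gauss degrees of subvarieties of very general abelian varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

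\begin{abstract}
Let $A$ be a very general polarized complex abelian variety of dimension $g$, and $X$ a subvariety of dimension $0<d<g$ with arbitrary singularities. Then the Gauss degree of $X$ is at least $g!/(g-d)!$, and at least $2^{(g-d)/2}d!$. In the principally polarized case it follows that the least Gauss degree of a divisor is exactly $g!$, the degree of the theta divisor. We deduce lower bounds for Euler characteristics of perverse sheaves on $A$ and for Betti numbers of varieties mapping to $A$.
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $A$ be a complex abelian variety of dimension $g\ge2$, $X$ an irreducible closed subvariety of dimension $d$, and $\Lambda_X\subset A\times H^0(A,\Omega^1_A)$ its conormal variety. The \emph{Gauss degree} $\gdeg X$ is the degree of the projection
$$\Lambda_X\to H^0(A,\Omega^1_A),$$
taken to be $0$ if the projection is not dominant. It is
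\begin{enumerate}
\item[(i)] the number of zeros of a general invariant $1$-form on the smooth locus of $X$;
\item[(ii)] the degree of the classical Gauss map $X\dashrightarrow\PP^{g-1}$, if $X$ is a divisor;
\item[(iii)] the topological Euler characteristic of $X$ up to sign, if $X$ is smooth.
\end{enumerate}
The Euler characteristic of a perverse sheaf on $A$ is a sum of Gauss degrees \cite{FK}, and it is the dimension of the associated representation of the Tannaka group \cite{KW}. So the first numerical question in the inverse Galois problem for these groups (see \cite{Kr}) is how small $\gdeg X$ can be.

By \cite{W}, $\gdeg X>0$ unless $X$ is stable under a nonzero abelian subvariety. For smooth $X$ with ample normal bundle, lower bounds are given in \cite{JKLM}. Singularities lower the Gauss degree. For theta divisors, \cite{CGS} and \cite{CK} study how it drops from the generic value $g!$ on special loci. On a very general $A$ with $g\ge4$, every curve has geometric genus greater than $g(g-1)/2$ by \cite{P}. The papers \cite{EGFS} and \cite{ES} restrict the cohomology classes of subvarieties of a very general $A$. However, the class of a singular subvariety does not control its Gauss degree from below: isogenies produce divisors of arbitrarily large class and bounded Gauss degree.

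We make no assumption on the class or on the singularities. We determine the minimum for divisors, and we bound it in every dimension.

\begin{thm}\label{thm:A}
Let $A$ be very general among polarized abelian varieties of dimension $g$ and of a fixed type. If $0<d<g$, then
$$\gdeg X\ \ge\ \frac{g!}{(g-d)!}.$$
In particular every irreducible divisor of $A$ has Gauss degree at least $g!$. If the polarization is principal, then the theta divisor attains this bound.
\end{thm}

For small $d$ the next bound is stronger.

\begin{thm}\label{thm:B}
Under the same assumptions, $\gdeg X\ge 2^{(g-d)/2}\,d!$.
\end{thm}

Let $N(g,d)$ be the larger of the two bounds.

\begin{cor}\label{cor:main}
Let $A$ be as in Theorem~\ref{thm:A}.
\begin{enumerate}
\item[(a)] Let $P$ be a simple perverse sheaf on $A$ which is not a shifted local system. If its support has dimension $0<d<g$, then $\chi(A,P)\ge N(g,d)$. If its support is $A$, then $\chi(A,P)\ge g!$.
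\item[(b)] If a smooth projective variety $Y$ has a morphism to $A$ whose image has dimension $0<d<g$, then $b_d(Y)\ge N(g,d)$.
\end{enumerate}
\end{cor}

Theorems~\ref{thm:A} and \ref{thm:B} are proved in \S\ref{sec:A} and \S\ref{sec:B}. When $d\ge\epsilon g$ for a fixed $\epsilon>0$, they show that the logarithm of the least Gauss degree has order $g\log g$ (Example~\ref{ex:ci}). We do not determine the minimum in codimension greater than one, nor its order of growth when $d=o(g)$.

The plan of the article is the following. In \S\ref{sec:prelim} we collect facts on valuations and generic abelian varieties. In \S\ref{sec:delta} we extend the Gauss degree to semiabelian varieties, as the induction requires. In \S\ref{sec:mumford} we recall the degenerations of toric rank one from \cite{M}, and compare the Gauss degree with those of the limits. For good reduction this comparison is the semicontinuity theorem of \cite{CK}. In \S\ref{sec:limit} we describe the limit of a subvariety. In \S\ref{sec:A} we degenerate one dimension at a time. The main point is that a variety dominating the abelian quotient of a generic semiabelian variety of toric rank $j$ has at least $j+1$ limits which contribute to the degree. This comes from Abel's theorem on a Tate curve, and the product of these numbers is the factorial. In \S\ref{sec:B} we follow translates of a divisor of $X$ through the same degenerations. Corollary~\ref{cor:main} is proved in \S\ref{sec:cor}, and \S\ref{sec:ex} contains examples.

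General notation is fixed in \S\ref{subsec:notation}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notation and convention}\label{subsec:notation}
All fields, including residue fields, have characteristic zero. Varieties are irreducible and defined over algebraically closed fields. Valuations are additive and real-valued. For a valued field $L$, we denote its valuation ring, residue field and completion by $L^\circ$, $\bar L$ and $\hat L$.

A valued field is \emph{large} if it is complete and algebraically closed with value group $\R$. Any field extension of a valued field embeds in a large field whose valuation extends the given one. The letter $K$ denotes a large field, with valuation $v$ and residue field $k$. Analytic spaces are those of \cite{Be}, and $\cH(x)$ is the completed residue field of a point $x$.

\subsection{Valuations}
We use the following two facts (\cite[Chap.~3]{EP}).
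\begin{enumerate}
\item[(V1)] If $L/F$ is finite, the sum of the residue degrees of the extensions to $L$ of a valuation of $F$ is at most $[L:F]$.
\item[(V2)] A finite extension $L/F$ of complete fields with the same value group is unramified. Thus $[L:F]=[\bar L:\bar F]$, and $L^\circ=F^\circ[\theta]$ where the minimal polynomial $P$ of $\theta$ has $P'(\theta)$ a unit.
\end{enumerate}

Let $L/K$ be finitely generated of transcendence degree $d$. A valuation of $L$ extending $v$ is \emph{divisorial} if $\bar L/k$ has transcendence degree $d$.

\begin{lemma}\label{lem:der}
Let $L$ carry a divisorial valuation, and let $u_1,\dots,u_d\in L^\circ$ reduce to a transcendence basis of $\bar L/k$. Then $\partial/\partial u_\nu$ extends continuously to $\hat L$, preserves $\hat L^\circ$, and induces $\partial/\partial\bar u_\nu$ on $\bar L$.
\end{lemma}
\begin{proof}
The valuation restricts to the Gauss valuation of $K(u_1,\dots,u_d)$, and the assertion is clear for the completion $F$ of this field. Apply (V2) to $\hat L/F$. A derivation $\partial$ of $F^\circ$ extends by $\partial\theta=-(\partial P)(\theta)/P'(\theta)\in\hat L^\circ$, and this formula commutes with reduction.
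\end{proof}

We also use the following form of \cite[Prop.~2.4.4]{Be}.
\begin{enumerate}
\item[(R)] Let $\mathfrak Z$ be an admissible affine formal $K^\circ$-scheme whose generic fibre $Z$ has pure dimension $d$. Then $\mathfrak Z_k$ has pure dimension $d$ and the reduction map $Z\to\mathfrak Z_k$ is surjective. The points reducing to generic points of $\mathfrak Z_k$ are finite in number, and every analytic function on $Z$ attains its maximum absolute value at one of them.
\end{enumerate}

\subsection{Generic data}
Let $\cB_n$ be the universal abelian scheme over a component, defined over $\bar\Q$, of the moduli space of principally polarized abelian varieties of dimension $n$ with level $3$ structure. Let $\cB_n^j$ be its $j$-th fibre power.

\begin{defn}
A tuple $(B,b_1,\dots,b_j)$, with $B$ principally polarized and $b_a\in B$, is \emph{generic} if it defines the generic point of $\cB_n^j$. A \emph{pair of type $(n,j)$} is $(G,c)$, where $G$ is an extension of a principally polarized $B$ of dimension $n$ by $T=\Gm^j$, and $c=(c_1,\dots,c_j)$ is a tuple of scalars. The polarization identifies the class of $G$ with a tuple $(b_1,\dots,b_j)$. The pair is \emph{generic} if $(B,b,c)$ defines the generic point of $\cB_n^j\times\mathbf A^j$.
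\end{defn}

Genericity is preserved by field extension. For generic data with $n\ge1$, $B$ is simple and the $b_a$ are $\Z$-linearly independent. Hence every nontrivial integral combination of the $b_a$ generates a Zariski dense subgroup of $B$.

\begin{lemma}\label{lem:spec}
Suppose given generic data over a field $F$, and arbitrary data of the same type over an algebraically closed field $F_1$. There is a large field $K\supset F$ with $k\supset F_1$ over which the generic data extend to $K^\circ$ and reduce to the other data.
\end{lemma}
\begin{proof}
Let $M$ be the moduli space in question, which is smooth and irreducible over $\bar\Q$. The order of vanishing at the given $F_1$-point is a valuation of $F_1(M)$ centred at that point. Extend it to a compositum of $F_1(M)$ and $F$ over $\bar\Q(M)$, and embed the compositum in a large field.
\end{proof}

\section{Gauss degrees on semiabelian varieties}\label{sec:delta}

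Let $G$ be a semiabelian variety over an algebraically closed field $k$, $T=\Gm^j$ a subtorus with coordinates $x_1,\dots,x_j$, $n=\dim G/T$ and $c\in k^j$. Let $W_c$ be the space of invariant $1$-forms on $G$ which restrict to $\sum c_a\,dx_a/x_a$ on $T$. It is an affine space of dimension $n$.

\begin{defn}\label{def:delta}
Let $Y$ be a variety of dimension $d$. A rational map $f\colon Y\dashrightarrow G$ is \emph{$T$-transversal} if $Y\dashrightarrow G/T$ is generically finite onto its image. Let $Y^\circ$ be a smooth dense open set on which the latter map is unramified. Then
$$\Sigma=\{(y,\omega)\in Y^\circ\times W_c\ ;\ (f^*\omega)(y)=0\}$$
is an affine bundle of rank $n-d$ over $Y^\circ$. We define $\delta(f;T,c)$ to be the degree of $\Sigma\to W_c$, or $0$ if this map is not dominant. If $T$ is trivial we write $\delta(f)$.
\end{defn}

This number depends only on the point of $G(k(Y))$ given by $f$. It is unchanged by translations and by extension of $k$, and it equals $1$ if $d=0$. If $G$ is abelian and $f$ has degree $e$ onto its image $Z$, then $\delta(f)=e\gdeg Z$. If $d=n$, then $\Sigma=Y^\circ$ and we obtain a rational map $\gamma\colon Y\dashrightarrow W_c$.

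\begin{lemma}\label{lem:enlarge}
Let $T'=\Gm\times T$ be a subtorus of $G$. Let $c_0$ be the function on $W_c$ giving the coefficient of $dx_0/x_0$ on the new factor, and $k_1$ an algebraic closure of $k(c_0)$.
\begin{enumerate}
\item If $f$ is $T'$-transversal, then $\delta(f;T,c)=\delta(f_{k_1};T',(c_0,c))$.
\item Let $f$ be $T$-transversal with $d=n$, and suppose that $\kappa=\gamma^*c_0$ is transcendental over $k(G/T')$. Then the components $Y_i$ of the geometric generic fibre of $\kappa$ have dimension $n-1$, the maps $f|_{Y_i}$ are $T'$-transversal, and
$$\delta(f;T,c)=\sum_i\delta(f|_{Y_i};T',(c_0,c)).$$
\item If $G/T$ is abelian and $f$ is $T$-transversal with image $Z\subset G/T$, then $\delta(f)\ge\gdeg Z$.
\end{enumerate}
\end{lemma}
\begin{proof}
The degree of $\Sigma\to W_c$ can be computed on the geometric generic fibres over the $c_0$-line. This gives (1).

In (2), $Y\dashrightarrow G/T'\times\mathbf A^1$ is dominant and generically finite, so each $f|_{Y_i}$ is $T'$-transversal. For general $y\in Y_i$ the form $\gamma(y)$ lies in $W_{(c_0,c)}$, and its pullback to $Y_i$ vanishes at $y$. Only one form has these properties. So $\gamma|_{Y_i}$ is the map attached to $f|_{Y_i}$, which proves (2).

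In (3), $\delta(f)$ is the degree of a morphism from an irreducible variety to a vector space of the same dimension. It therefore bounds the number of isolated points in any fibre. The fibre over a general form pulled back from $G/T$ is finite and has at least $\gdeg Z$ points.
\end{proof}

\begin{lemma}\label{lem:boundary}
Let $G$ be an extension of an abelian variety $B$ by $\Gm$, and $c\ne0$. Let $f$ be $\Gm$-transversal with $d=\dim B\ge1$. Let $D_1,\dots,D_s$ be distinct prime divisors of $B$. Suppose that for each $i$ there is a discrete valuation of $k(Y)$, centred at the generic point of $D_i$, at which $f$ is not regular. Then $\delta(f;\Gm,c)\ge\sum_i\gdeg D_i$.
\end{lemma}
\begin{proof}
Fix $i$ and write $\ord$ for the valuation. Let $p,u_2,\dots,u_d$ be \'etale coordinates at the generic point of $D_i$, with $D_i=\{p=0\}$. Let $x$ be the torus coordinate of $f$ in a trivialization of $G$ near that point, so that $\ord x\ne0$. The forms $dp/p,du_2,\dots,du_d$ are a basis of the logarithmic differentials at $\ord$. The coefficient of $dp/p$ in $dx/x$ has residue $\ord x/\ord p$.

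Fix $\eta_0\in W_c$ and a basis $\eta_1,\dots,\eta_d$ of $H^0(B,\Omega^1)$. Write $\gamma=\eta_0+\sum\gamma_\nu\eta_\nu$, so that $\sum\gamma_\nu\eta_\nu=-f^*\eta_0$ on $Y$. Since $\eta_0-c\,dx/x$ is a regular form on $B$ near the generic point of $D_i$, the $p\gamma_\nu$ are integral at $\ord$, and $\sum p\gamma_\nu\eta_\nu$ reduces to a nonzero multiple of $dp$. So $\gamma$ sends the centre of $\ord$ to the hyperplane at infinity of $W_c$, through the Gauss map of $D_i$.

If $\gdeg D_i>0$, then $\gamma$ is dominant and $\ord$ lies over that hyperplane with residue degree at least $\gdeg D_i$. We conclude by (V1).
\end{proof}

\section{Degenerations of toric rank one}\label{sec:mumford}

\subsection{The construction}\label{subsec:constr}
Let $n\ge1$, and let $(B',b'_0,\dots,b'_j)$ be generic over an algebraically closed field $k_0$, with $\dim B'=n-1$. Let $K$ be a large field containing $k_0$ as a trivially valued subfield. Let $G'$ be the extension of $B'$ by $T'=\Gm\times T$, $T=\Gm^j$, with classes $b'_0,\dots,b'_j$, and put $E'=G'/T$. These groups are defined over $k_0$, hence over $K^\circ$.

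For a complete extension $L/K$ there is a homomorphism
$$\val\colon G'(L)\to\R^{j+1}$$
with kernel $G'(L^\circ)$, which is the coordinatewise valuation on $T'(L)$. Choose $\Q$-linearly independent real numbers $q_0>0,q_1,\dots,q_j$, and a point $\Pi\in G'(K)$ above $b'_0$ with $\val\Pi=(q_0,\dots,q_j)$.

We normalize the sign in the identification of $B'$ with $\operatorname{Ext}(B',\Gm)$ so that $q_0>0$ is the positivity condition for the period. By \cite{M}, \cite{BL} and \cite[Chap.~III]{FC}, the quotient of $E'^{\an}$ by the image of $\Pi$ is then the analytification of a principally polarized abelian variety $B$ of dimension $n$ over $K$. The quotient of $G'^{\an}$ by $\Pi$ is an extension of $B^{\an}$ by $T^{\an}$, which is algebraic by GAGA. We call it $G$. Thus
$$B^{\an}=E'^{\an}/\Pi^{\Z},\qquad G^{\an}=G'^{\an}/\Pi^{\Z}.$$
The quotient maps are local isomorphisms, so they identify the spaces of invariant forms. The construction commutes with enlarging $K$.

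\subsection{Reduction of a rational map}
We treat two situations together.
\begin{enumerate}
\item[(I)] $\cG$ is an extension of an abelian scheme over $K^\circ$ by $T$, and $G=\cG_K$.
\item[(II)] $G$ is as in \S\ref{subsec:constr}, and $\cG=G'_{K^\circ}$.
\end{enumerate}
Let $f\in G(L)$ with $L=K(Y)$, and let $y$ be a divisorial valuation of $L$. Then $f$ lifts to $\tilde f\in\cG(\hat L)$. Since $K$ has value group $\R$, a translate of $\tilde f$ by a $K$-point of the maximal torus lies in $\cG(\hat L^\circ)$. We denote its reduction by $\bar f_y\in\cG_k(\bar L)$. It is a rational map from a variety of dimension $\dim Y$, well defined up to translation.

\begin{lemma}\label{lem:ineq}
Let $f$ be $T$-transversal and $c\in(K^\circ)^j$. If $y_1,\dots,y_r$ are distinct divisorial valuations and each $\bar f_{y_i}$ is $T$-transversal, then
$$\delta(f;T,c)\ge\sum_i\delta(\bar f_{y_i};T,\bar c).$$
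\end{lemma}
\begin{proof}
Choose a $K^\circ$-basis $\eta_1,\dots,\eta_n$ of the invariant forms on $\cG/T$, and an invariant form $\eta_0$ on $\cG$ lying in $W_c$. Write the elements of $W_c$ as $\eta_0+\sum\gamma_l\eta_l$.

Fix $y=y_i$, and let $\partial_1,\dots,\partial_d$ be the derivations of Lemma~\ref{lem:der}. The element $m_{\nu l}=\langle f^*\eta_l,\partial_\nu\rangle$ of $L$ may be computed from $\tilde f$, or from its integral translate. Hence $m_{\nu l}\in L^\circ$, and it reduces to the corresponding element for $\bar f_y$. The equations of $\Sigma$ are
$$m_{\nu0}+\sum_{l=1}^n m_{\nu l}\gamma_l=0\qquad(1\le\nu\le d).$$
As $\bar f_y$ is $T$-transversal, we may renumber so that $\det(m_{\nu l})_{1\le\nu,l\le d}$ is a unit. Then $K(\Sigma)=L(\gamma_{d+1},\dots,\gamma_n)$. Give this field the Gauss extension $y'$ of $y$. Its residue field is $k(\bar\Sigma)$, where $\bar\Sigma$ is the variety attached to $\bar f_y$. By Cramer's rule, $\gamma_1,\dots,\gamma_n$ are integral at $y'$ and reduce to the coordinates of $\bar\Sigma\to W_{\bar c}$.

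If $\delta(\bar f_y;T,\bar c)>0$, these residues are algebraically independent. Then $y'$ extends the Gauss valuation of $K(\gamma_1,\dots,\gamma_n)$, with residue degree $\delta(\bar f_y;T,\bar c)$. The valuations $y_i'$ are distinct, so (V1) proves the lemma.
\end{proof}

\begin{cor}\label{cor:good}
In situation {\rm(I)}, let $f$ be $T$-transversal with image $Z\subset G/T$. Let $Z_\alpha$ be the components of the special fibre of the closure of $Z$. There are $T$-transversal rational maps $f_\alpha$ to $\cG_k$, whose images in $\cG_k/T$ are the $Z_\alpha$, such that $\delta(f;T,c)\ge\sum\delta(f_\alpha;T,\bar c)$. In particular, if $T$ is trivial, then $\gdeg Z\ge\sum\gdeg Z_\alpha$.
\end{cor}
\begin{proof}
By (R), $Z_\alpha$ has the same dimension as $Z$, and its generic point is the centre of a divisorial valuation of $K(Z)$. Extend these valuations to $K(Y)$ and apply Lemma~\ref{lem:ineq}.
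\end{proof}

\section{The limit of a subvariety}\label{sec:limit}

We keep the notation of \S\ref{subsec:constr}. Let $Z\subset B$ be a subvariety of dimension $d\le n-1$, and $\tilde Z$ the preimage of $Z^{\an}$ in $E'^{\an}$.

\begin{defn}
The \emph{height} $\hgt(x)$ of $x\in E'^{\an}$ is the coordinate of index $0$ of $\val$. The \emph{shadow} $\sh(x)\subset B'_k$ is the closure of the reduction of the image of $x$ in $B'^{\an}$. A point of $\tilde Z$ is \emph{active} if its shadow has dimension $d$.
\end{defn}

Translation by $\Pi$ adds $q_0$ to heights and translates shadows by $b'_0$. An active point $y$ maps to a divisorial valuation of $K(Z)$, and distinct $\Pi$-orbits give distinct valuations. The reduction $\bar f_y$ of the inclusion $Z\subset B$ maps to $E'_k$, and it is generically finite over $\sh(y)$.

Let $P\to B'_k$ be the $\PP^1$-bundle which compactifies $E'_k$ by two sections. We say that $y$ \emph{has a boundary over} a subvariety $D\subset B'_k$ if the closure in $P$ of the image of $\bar f_y$ meets one of the two sections above the generic point of $D$.

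\begin{lemma}\label{lem:limit}
The following hold.
\begin{enumerate}
\item The active points form finitely many $\Pi$-orbits.
\item For any $x\in\tilde Z$ there is an active point whose shadow contains $\sh(x)$.
\item Suppose that $\hgt(x)$ is not the height of an active point. Then there are a subvariety $D\supset\sh(x)$ of dimension $d-1$ and two distinct active points which have a boundary over $D$.
\item If $d\ge1$, then there is an $x$ as in {\rm(3)}.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $S\subset\R$ be a nonempty discrete set stable under $q_0\Z$. It defines a $\Pi$-equivariant formal model of $E'^{\an}$. Over an affine open set of $B'$ trivializing $E'$, the model has one chart $uu'=a$, with $v(a)=t'-t$, for each pair of consecutive elements $t<t'$ of $S$. The special fibre is a chain $(P_t)_{t\in S}$ of copies of $P$, glued along sections. A point of height $t\in S$ reduces into the open part $E'_k$ of $P_t$. A point of height between $t$ and $t'$ reduces into $P_t\cap P_{t'}$.

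Let $Z_0$ be the special fibre of the flat closure of $\tilde Z$. By (R) it has pure dimension $d$, and each $P_t$ meets finitely many of its components. The active points are the points reducing to the generic point of a component which is generically finite over its image in $B'_k$. This proves (1).

Now enlarge $S$ so that it contains $\hgt(x)$ and the heights of all active points. Then no component of $Z_0$ lies in a section $P_t\cap P_{t'}$. So each component lies in a unique $P_t$ and is of one of two kinds. Either it is \emph{horizontal}, that is, the closure of the reduction of an active point. Or it is \emph{ruled}, that is, the full preimage in $P_t$ of a subvariety of $B'_k$ of dimension $d-1$.

\begin{claim}\label{claim:both}
A point $z$ of $Z_0\cap P_t\cap P_{t'}$ lies on a component contained in $P_t$ and on a component contained in $P_{t'}$.
\end{claim}

Take an affine formal neighbourhood of $z$ in the closure of $\tilde Z$, inside a chart $uu'=a$, such that all components of its special fibre pass through $z$. Suppose that they all lie in $\{u'=0\}$. Then $|u|=1$, and hence $|u'|=|a|$, at the points reducing to their generic points. By (R), $|u'|\le|a|$ on the whole generic fibre of the neighbourhood, and so $|u|=1$ there. But $|u|<1$ at a point reducing to $z$. The other case is symmetric, and the claim follows.

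The reduction of $x$ lies on a component in $P_t$, where $t=\hgt(x)$. If this component is horizontal, then $t$ is the height of an active point and (2) holds. Otherwise it is ruled over some $D\supset\sh(x)$. Apply the claim to the generic point of its intersection with the next bundle $P_{t'}$. We obtain a component in $P_{t'}$ which is either horizontal with a boundary over $D$, or ruled over $D$. In the second case we repeat the step.

If this never stopped, then $Z_0$ would contain the ruled variety over $D$ in $P_s$ for all large $s\in S$. Applying $\Pi^{-l}$, one fixed $P_s$ would contain the ruled components over $D-lb'_0$ for all large $l$. Then a nonzero multiple of $b'_0$ would stabilize $D$. This is impossible, because $D\ne B'_k$ and that multiple generates a dense subgroup. So we reach an active point of height greater than $t$ with a boundary over $D$. Going in the other direction we reach one of height less than $t$. This proves (2) and (3).

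For (4), take a horizontal component in some $P_t$. Suppose that it met neither section. Then it would be a complete subvariety of $E'_k$, and it would contain a curve $C$ not contracted in $B'_k$. The line bundle with class $b_0'$ would be trivial on $C$. Since $B'$ is simple, the pullback from $\operatorname{Pic}^0(B')$ to the Jacobian of the normalization of $C$ has finite kernel. So $b'_0$ would be torsion, a contradiction. Hence the component meets a section. A point of $\tilde Z$ reducing into that section has height outside $S$.
\end{proof}

\section{Proof of Theorem~\ref{thm:A}}\label{sec:A}

\subsection{Dominant maps}
We keep the notation of \S\ref{subsec:constr}.

\begin{lemma}\label{lem:abel}
Let $j\ge1$, and let $c_1,\dots,c_j\in k_0$ be $\Q$-linearly independent. Let $f\in G(L)$ be $T$-transversal of dimension $n$. Then there are at least $j+1$ divisorial valuations $y$ of $L$ such that $\bar f_y$ satisfies the hypotheses of Lemma~{\rm\ref{lem:enlarge}(2)} for $T\subset T'\subset G'_k$.
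\end{lemma}
\begin{proof}
{\it Step 1.} A rational section of $G'\to B'$ over $k_0$ gives rational coordinates $x_0,\dots,x_j$ on $G'$. Let $\eta\in B'^{\an}$ be the point reducing to the generic point of $B'_k$. On points above $\eta$ we have $\val=(v(x_0),\dots,v(x_j))$.

The fibre of $E'^{\an}$ above $\eta$ is the analytic multiplicative group over $\cH(\eta)$, with coordinate $x_0$. Let $\xi_t$ be its Gauss point of height $t$. The residue field of $\cH(\xi_t)$ is $k(B')(z)$, where $z$ is the residue of $x_0$ divided by a constant. Thus $\xi_t$ maps to a divisorial valuation $v_t$ of $K(B)$, with completion $\cH(\xi_t)$. We have $\Pi\xi_t=\xi_{t+q_0}$, and $v_t=v_{t'}$ if and only if $t-t'\in q_0\Z$.

The field $L$ is finite over $K(B)$, of degree $e$ say. Every extension $y$ of $v_t$ to $L$ is divisorial. Its residue field $\bar L_y$ is finite over $k(B')(z)=k(E')$, so $\bar f_y$ is $T$-transversal of dimension $n$.

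\smallskip
{\it Step 2.} Choose a rational section $s$ of $G\to B$, and write $f=u\cdot s$ with $u=(u_1,\dots,u_j)\in T(L)$. Since $G'^{\an}=G^{\an}\times_{B^{\an}}E'^{\an}$, the section $s$ pulls back to a $\Pi$-equivariant meromorphic section $\tilde s$ of $G'^{\an}\to E'^{\an}$. For $1\le a\le j$ put
$$h_a=x_a(\tilde s)^e\cdot N_{L/K(B)}(u_a),\qquad \varphi_a(t)=v(h_a(\xi_t)).$$
The function $h_a$ is meromorphic and nonzero on the fibre above $\eta$, because $\xi_t$ lies over the generic point of $B$. On any closed annulus of the fibre it is a quotient of two convergent Laurent series. Hence $\varphi_a$ is continuous and piecewise linear with integer slopes. The equivariance of $\tilde s$ gives
\begin{equation}\label{eq:period}
\varphi_a(t+q_0)=\varphi_a(t)+eq_a.
\end{equation}

Call $t$ a \emph{break} if some $\varphi_a$ is not affine near $t$. The breaks form a discrete set stable under $q_0\Z$. It is not empty, since otherwise \eqref{eq:period} would give $q_1\in\Q q_0$. Let $t_1<\dots<t_r<t_{r+1}=t_1+q_0$ be consecutive breaks. Then
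$$q_0=\sum_{i=1}^r(t_{i+1}-t_i),\qquad eq_a=\sum_{i=1}^r n_{ai}(t_{i+1}-t_i),$$
where $n_{ai}\in\Z$ are the slopes of $\varphi_a$. As $q_0,\dots,q_j$ are $\Q$-linearly independent, we obtain $r\ge j+1$.

\smallskip
{\it Step 3.} It remains to find a suitable $y$ above $v_t$ for each break $t$. Suppose that $\varphi_a$ is not affine near $t$. Let $\bar h_a\in k(B')(z)$ be the residue of $h_a(\xi_t)$ divided by a constant. The right slope of $\varphi_a$ at $t$ is the order of $\bar h_a$ at $z=0$, and the left slope is minus its order at $z=\infty$. These differ, so $\bar h_a$ has a zero or a pole at some other place of $k(B')(z)$ over $k(B')$.

For $y$ above $v_t$, the point $\tilde f=u\cdot\tilde s(\xi_t)$ is a lift of $f$ to $G'(\hat L_y)$, and
$$h_a(\xi_t)=\prod_{y\mid v_t}N_{\hat L_y/\cH(\xi_t)}\bigl(x_a(\tilde f)\bigr).$$
Let $z,\bar x_1,\dots,\bar x_j$ be the coordinates of $\bar f_y$. By (V2), $\bar h_a$ is, up to a constant, the product over $y$ of the norms of $\bar x_a$ from $\bar L_y$ to $k(B')(z)$. So for some $y$ there is a place $\mathfrak p$ of the one-variable function field $\bar L_y/k(B')$ with
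$$\ord_{\mathfrak p}z=0,\qquad \ord_{\mathfrak p}\bar x_a\ne0.$$

Let $\kappa\in\bar L_y$ be the function of Lemma~\ref{lem:enlarge}(2). In the differentials of $\bar L_y$ over $k(B')$, its definition gives
$$\kappa\,\frac{dz}{z}+\sum_{l=1}^jc_l\,\frac{d\bar x_l}{\bar x_l}=0.$$
The sum has residue $\sum c_l\ord_{\mathfrak p}\bar x_l$ at $\mathfrak p$. This is nonzero, because the $c_l$ are $\Q$-linearly independent. The form $dz/z$ is regular at $\mathfrak p$. Therefore $\kappa$ has a pole at $\mathfrak p$, and it is transcendental over $k(B')$.
\end{proof}

\subsection{The induction}

\begin{prop}\label{prop:A}
Let $(G,c)$ be a generic pair of type $(n,j)$, and $f$ a $T$-transversal map of dimension $d$. If $d<n$ or $j\ge1$, then
$$\delta(f;T,c)\ge\frac{(n+j)!}{(n+j-d)!}.$$
\end{prop}
\begin{proof}
We use induction on $n$. The case $d=0$, which includes $n=0$, is clear. Let $n\ge1$.

In \S\ref{subsec:constr}, choose $k_0$ so that it contains elements $c_1,\dots,c_j$ algebraically independent over the field of moduli of $(B',b'_0,\dots,b'_j)$. By Lemma~\ref{lem:spec} and Corollary~\ref{cor:good}, it suffices to prove the bound for the resulting pair $(G,c)$, and for maps $f$ defined over any extension of $K$. Enlarging $K$, we may assume that $f$ is defined over $K$. Note that for $c_0$ transcendental over $k$, the pair $(G',(c_0,c))$ is generic of type $(n-1,j+1)$.

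\smallskip
{\it Case 1: $d<n$.} Let $Z\subset B$ be the image of $f$. By Lemma~\ref{lem:limit}(2) there is an active point. Extend the corresponding valuation of $K(Z)$ to a valuation $y$ of $L$. Then $\bar f_y$ is $T'$-transversal. By Lemmas~\ref{lem:ineq} and \ref{lem:enlarge}(1) and the induction hypothesis,
$$\delta(f;T,c)\ge\delta(\bar f_y;T',(c_0,c))\ge\frac{(n+j)!}{(n+j-d)!}.$$

{\it Case 2: $d=n$ and $j\ge1$.} Take the $j+1$ valuations of Lemma~\ref{lem:abel}. For each of them, Lemma~\ref{lem:enlarge}(2) and the induction hypothesis in dimension $n-1$ give $\delta(\bar f_y;T,c)\ge(n+j)!/(j+1)!$. By Lemma~\ref{lem:ineq},
$$\delta(f;T,c)\ge(j+1)\,\frac{(n+j)!}{(j+1)!}=\frac{(n+j)!}{j!}.$$
This is the required bound.
\end{proof}

\subsection{Completion of the proof}\label{subsec:end}
The principally polarized complex abelian varieties which are not generic form a countable union of proper closed subsets of the moduli space. A very general $A$ of any type therefore has an isogeny $\phi$ onto a generic principally polarized one. Since $\phi$ is \'etale,
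$$\gdeg X=\deg(X\to\phi(X))\cdot\gdeg\phi(X)\ge\gdeg\phi(X).$$
So the inequality of Theorem~\ref{thm:A} is the case $j=0$, $n=g$ of Proposition~\ref{prop:A}.

A general theta divisor $\Theta$ is smooth \cite{AM}. Its Gauss map is then a morphism given by sections of $\mathcal O_\Theta(\Theta)$, and has degree $\Theta^g=g!$. This completes the proof of Theorem~\ref{thm:A}.

\section{Proof of Theorem~\ref{thm:B}}\label{sec:B}

\subsection{A weight function}
Put $\rho(0)=\rho(1)=1$, $\rho(2)=\sqrt2$, and $\rho(m)=(m+1)/2$ for $m\ge3$.

\begin{lemma}\label{lem:rho}
Let $r\ge1$, and let $m,m_1,\dots,m_r$ be nonnegative integers.
\begin{enumerate}
\item If $\sum m_\alpha\ge m$, then $\sum\rho(m_\alpha)\ge\rho(m)$.
\item Suppose that $\sum m_\alpha\ge2m-r$, and that $m_1\ge2$ if $r=1$. Then $\sum\rho(m_\alpha)\ge\sqrt2\,\rho(m)$.
\item $\max(2,m)\ge\sqrt2\,\rho(m)$.
\end{enumerate}
\end{lemma}
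\begin{proof}
The function $\rho$ is nondecreasing and subadditive, which gives (1). Part (3) is immediate.

In (2), let first $r=1$. If $m\le1$, then $\rho(m_1)\ge\sqrt2$. If $m\ge2$, then $\rho(m_1)\ge\rho(2m-1)=m$, and (3) applies. Now let $r\ge2$. If $m\le2$, the sum is at least $2$. If $m\ge3$, we use $\rho(l)\ge\frac{\sqrt2}{3}(l+1)$, valid for all $l\ge0$. It shows that the sum is at least $\frac{2\sqrt2}{3}m\ge\sqrt2\,\frac{m+1}2$.
\end{proof}

\subsection{Marked subvarieties}
Let $b_1,\dots,b_j$ be points of an abelian variety $B$, and $Z\subset B$ a subvariety of dimension $d\ge1$. We say that $Z$ \emph{has $m$ marks} if there are a subvariety $D\subset B$ of dimension $d-1$ and a set $\Lambda\subset\Z^j$ of $m$ elements with
$$D+\lambda\cdot b\subset Z\qquad(\lambda\in\Lambda).$$
Every $Z$ has $0$ marks.

\begin{prop}\label{prop:B}
Let $(B,b_1,\dots,b_j)$ be generic with $\dim B=n$. If $Z$ has dimension $0<d<n$ and has $m$ marks, then
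$$\gdeg Z\ge2^{(n-d)/2}\,d!\,\rho(m).$$
\end{prop}
\begin{proof}
We fix $d$ and use induction on $n$.

\smallskip
{\it Step 1.} Let $(B',b'_0,\dots,b'_j)$, $E'$, $q_0,\dots,q_j$ and $B$ be as in \S\ref{subsec:constr}. The group $G$ is not used here. Choose $\tilde b_a\in E'(K)$ above $b'_a$ of height $q_a$, and let $b_a\in B(K)$ be its image. It suffices to prove the bound for this tuple, over every extension of $K$.

Indeed, specialize the generic tuple to it by Lemma~\ref{lem:spec}. Let $D_1$ be a component of the limit of $D$. Each $D_1+\lambda\cdot b$ lies in some component of the limit of $Z$. So these components have $m_\alpha$ marks with $\sum m_\alpha\ge m$, and we apply Corollary~\ref{cor:good} and Lemma~\ref{lem:rho}(1).

We may now assume that $Z$ and $D$ are defined over $K$. Let $y_1,\dots,y_r$ represent the orbits of active points of $\tilde Z$, and put $Z_\alpha=\sh(y_\alpha)$ and $f_\alpha=\bar f_{y_\alpha}$. By Lemmas~\ref{lem:limit} and \ref{lem:ineq}, $r\ge1$ and
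\begin{equation}\label{eq:sum}
\gdeg Z\ge\sum_\alpha\delta(f_\alpha).
\end{equation}

{\it Step 2.} Let $m\ge1$. By Lemma~\ref{lem:limit}(2) applied to $D$, there is $x\in\tilde D$ whose shadow $D'$ has dimension $d-1$. For $\lambda\in\Lambda$, let $x_\lambda\in\tilde Z$ be the translate of $x$ by $\prod\tilde b_a^{\lambda_a}$. Its shadow is $D'+\sum\lambda_ab'_a$, and its height is $\hgt(x)+\sum\lambda_aq_a$. These heights are pairwise incongruent modulo $q_0$. Hence at most $r$ of them are heights of active points.

Apply Lemma~\ref{lem:limit}(2) to those $x_\lambda$, and Lemma~\ref{lem:limit}(3) to the others. Each active point obtained has the form $\Pi^{-\lambda_0}y_\alpha$, and it gives an inclusion
$$D'+\lambda_0b'_0+\lambda_1b'_1+\dots+\lambda_jb'_j\subset Z_\alpha.$$
We obtain at least $2m-r$ distinct triples $(\alpha,\lambda_0,\lambda)$ in this way. For at least $2(m-r)$ of them, $y_\alpha$ has a boundary over the left hand side. In particular $Z_\alpha$ has $m_\alpha$ marks with respect to $b'_0,\dots,b'_j$, where $\sum m_\alpha\ge2m-r$. These assertions are trivial for $m=0$.

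\smallskip
{\it Step 3.} Let $n=d+1$, so that $Z_\alpha=B'_k$. By Lemma~\ref{lem:enlarge}(1), $\delta(f_\alpha)=\delta(f_\alpha;\Gm,c_0)$ with $c_0$ transcendental. Proposition~\ref{prop:A} for the type $(d,1)$ shows that this is at least $(d+1)!\ge2\,d!$.

For fixed $\alpha$, distinct $(\lambda_0,\lambda)$ give distinct divisors of $B'_k$, since no nontrivial integral combination of the $b'_a$ stabilizes a divisor. Each of these divisors has Gauss degree at least $d!$ by Proposition~\ref{prop:A}. If $y_\alpha$ has a boundary over one of them, then the normalization of the closure of $f_\alpha$ in $P$ has a prime divisor above it along which $f_\alpha$ is not regular. By Lemma~\ref{lem:boundary}, $\sum\delta(f_\alpha)\ge2(m-r)\,d!$.

Therefore, by \eqref{eq:sum} and Lemma~\ref{lem:rho}(3),
$$\gdeg Z\ge2\,d!\max(r,m-r)\ge d!\max(2,m)\ge\sqrt2\,d!\,\rho(m).$$

{\it Step 4.} Let $n\ge d+2$. If $r=1$, then $Z_1$ has at least two marks. For $m\ge2$ this follows from Step 2. For $m\le1$ we discard the given marks. Lemma~\ref{lem:limit}(3) and (4) give two points of the orbit of $y_1$ whose shadows contain a common subvariety of dimension $d-1$. So $Z_1$ contains two translates of that subvariety by distinct multiples of $b'_0$.

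By \eqref{eq:sum}, Lemma~\ref{lem:enlarge}(3), the induction hypothesis and Lemma~\ref{lem:rho}(2),
$$\gdeg Z\ge\sum_\alpha\gdeg Z_\alpha\ge2^{(n-1-d)/2}d!\sum_\alpha\rho(m_\alpha)\ge2^{(n-d)/2}d!\,\rho(m).$$
This completes the induction.
\end{proof}

Theorem~\ref{thm:B} follows from the case $j=m=0$, by the isogeny argument of \S\ref{subsec:end}.

\section{Proof of Corollary~\ref{cor:main}}\label{sec:cor}

Let $P$ be a perverse sheaf on $A$ with characteristic cycle $\sum n_Z\Lambda_Z$, where $n_Z\ge0$. By \cite[Theorem~1.3]{FK},
$$\chi(A,P)=\sum_Z n_Z\gdeg Z.$$
If $P$ is simple with support $X$, then $n_X>0$. This gives the first assertion of (a).

Suppose that the support is $A$ and that $n_Z=0$ for every divisor $Z$. Then $P$ is a shifted local system outside a closed set of codimension at least two. This local system extends to $A$, and $P$ is its intermediate extension. So $P$ is a shifted local system on $A$, contrary to the assumption. Hence $n_Z>0$ for some divisor $Z$, and $\chi(A,P)\ge g!$.

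For (b), let $X$ be the image of $Y$ and $P$ the perverse intersection complex of $X$. By the decomposition theorem \cite{BBD}, $P[-d]$ is a direct summand of the direct image of $\mathbf C_Y$. Hence $b_d(Y)\ge\dim H^0(A,P)$. For a general rank one local system $\mathcal L$ on $A$, the cohomology of $P\otimes\mathcal L$ is concentrated in degree zero \cite{KW}. By semicontinuity $\dim H^0(A,P)\ge\chi(A,P)$, and (a) applies.

\section{Examples}\label{sec:ex}

\begin{example}\label{ex:ci}
Let $(A,\Theta)$ be very general and principally polarized. Let $X$ be the intersection of $e=g-d$ general translates of $\Theta$. It is smooth and connected, and its cotangent bundle has total Chern class $(1-\Theta)^{-e}$. Thus the least Gauss degree $\mu(g,d)$ of a $d$-dimensional subvariety satisfies
$$\frac{g!}{e!}\ \le\ \mu(g,d)\ \le\ \binom{g-1}{e-1}\,g!.$$
For fixed $e$ the two sides differ by a polynomial factor in $g$. If $e=o(g)$, then $\log\mu(g,d)\sim g\log g$. If $d\ge\epsilon g$, then $\log\mu(g,d)$ has order $g\log g$.
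\end{example}

\begin{example}
The number $j+1$ in Lemma~\ref{lem:abel} cannot be increased. Let $n=1$, and let $f$ be the rational section of $G\to B$ whose $a$-th coordinate has divisor $\pm((b_a)-(0))$. For a generic pair, $\gamma\colon B\dashrightarrow\mathbf A^1$ has simple poles at $0,b_1,\dots,b_j$ and no other pole. Hence $\delta(f;T,c)=j+1$, which is the bound of Proposition~\ref{prop:A}.
\end{example}

\begin{example}
The theta divisor of a hyperelliptic Jacobian has Gauss degree $2^{g-1}$ (see \cite{CGS}), which is less than $g!$ for $g\ge3$. By the formula of \S\ref{subsec:end}, its image under any isogeny has Gauss degree at most $2^{g-1}$. An isogeny class is Zariski dense in the moduli space. So the words ``very general'' in Theorem~\ref{thm:A} cannot be replaced by ``general''.
\end{example}

\end{document}
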